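\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\ki}{\mathcal{I}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Pic}{{\rm Pic}}

\begin{document}

\title{Cyclicity in top degree over arithmetic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the cyclicity theorem of Albert, Brauer, Hasse, and Noether to function fields of varieties of dimension at most four over number fields and $p$-adic fields. Finitely many classes in the top Galois cohomology modulo $n$ are always symbols that differ only in their character. No roots of unity are required, and $n$ is arbitrary up to a condition at the prime two. Over finite fields, and over $p$-adic fields when $p\nmid n$, the result holds in every dimension.
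\end{abstract}

\maketitle

A Brauer class of order $n$ over a global field $K$ is the class of a cyclic algebra of degree $n$. In cohomological terms, every element of $H^2(K,\ZZ/n(1))$ is a cup product $\chi\cup\{f\}$ of a character and an element $f\in K^\ast$. In particular, period and index coincide.

Now let $k$ be a finite field, a number field, or a $p$-adic field, and let $K$ be the function field of a geometrically integral $k$-variety of dimension $e$. We put $d=e$ if $k$ is finite and $d=e+1$ otherwise, and we assume $d\geq1$. Since the work of Kato \cite{Ka2}, the group
$$H^{d+1}(K,\ZZ/n(d))$$
has been regarded as the analogue for $K$ of the Brauer group of a global field. Its elements of the form $\chi\cup\{f_1,\ldots,f_d\}$, with $\chi\in H^1(K,\ZZ/n)$ and $f_i\in K^\ast$, are called \emph{symbols}.

The index of a finite set of classes is the greatest common divisor of the degrees of the finite extensions that split all of them. Period-index bounds in higher degree were conjectured by Krashen \cite{Kr}. The following is the top degree case of the bound proposed by Harbater, Hartmann, and Krashen \cite[\S 2]{HHK2}.

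\begin{conj}\label{conj}
For a prime $\ell$, the index of any finite subset of $H^{d+1}(K,\ZZ/\ell(d))$ divides $\ell$.
\end{conj}

For $d=2$ and $\mu_\ell\subset K$, every single class is known to be a symbol. This was shown by Parimala and Suresh for $p$-adic curves \cite{PS1} and for surfaces over finite fields \cite{PS2}, both with $\ell\neq p$, and by Suresh for curves over totally imaginary number fields \cite{Su}. Simultaneous splitting for curves over complete discretely valued fields is studied in \cite{HHK2,DPSU}. For $\ell=2$ and $k$ finite or $p$-adic, the Tsen--Lang theorem and Leep's theorem \cite{Leep} allow one to treat single classes in any dimension by means of quadratic forms.

\subsection{Symbols with common entries}
In characteristic zero we impose the following condition, where $2^r$ is the largest power of two dividing $n$:
\begin{equation}\tag{$\ast$}
\text{if $r>0$, then $k$ has no real place and $k(\mu_{2^r})/k$ is cyclic.}
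\end{equation}
It holds whenever $n$ is odd or $\sqrt{-1}\in k$. Its second part excludes the special case of the Grunwald--Wang theorem.

\begin{thm}\label{thm1}
Assume one of the following.
\begin{enumerate}
\item[(i)] $k$ is a number field or a $p$-adic field, $e\leq4$, and $n$ satisfies $(\ast)$.
\item[(ii)] $k$ is a $p$-adic field and $p\nmid n$.
\item[(iii)] $k$ is finite.
\end{enumerate}
Then for any $\alpha_1,\ldots,\alpha_s\in H^{d+1}(K,\ZZ/n(d))$ there exist $f_1,\ldots,f_d\in K^\ast$ and $\chi_1,\ldots,\chi_s\in H^1(K,\ZZ/n)$ such that
$$\alpha_j=\chi_j\cup\{f_1,\ldots,f_d\}\quad\text{for all }j.$$
\end{thm}

In these cases, a class of order $n$ is therefore split by a cyclic extension of degree $n$. Also, all the $\alpha_j$ are split by adjoining one $n$-th root of $f_1$, so Conjecture \ref{conj} holds. If $\mu_n\subset K$ and $n$ is invertible in $K$, then $K^M_{d+1}(K)/n$ consists of symbols; for global fields compare Lenstra \cite{Len}.

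We have not been able to remove the hypothesis $e\leq4$ in (i). It is used only to invoke the $p$-primary part of Kato's conjecture for smooth projective varieties of dimension at most $e$ over finite fields. Granting that conjecture, the proof gives (i) for all $e$.

\subsection{Prescribing local invariants}
The places of a global field are replaced by the \emph{flags} of $K$, i.e.\ by valuations $v$ with lexicographically ordered value group $\ZZ^d$. Every flag defines a local invariant $\inv_v$ with values in $\QQ/\ZZ$. The main step is the following result, which has no restriction on the dimension.

\begin{thm}\label{thm2}
Assume that $k$ is finite or that $n$ satisfies $(\ast)$. Consider classes $\alpha_1,\ldots,\alpha_s\in H^{d+1}(K,\QQ/\ZZ(d))$, of odd order if $k$ has a real place, whose local invariants are all killed by $n$. Then there exist $f_i\in K^\ast$ and $\chi_j\in H^1(K,\ZZ/n)$ such that $\alpha_j$ and $\chi_j\cup\{f_1,\ldots,f_d\}$ have the same invariant at every flag.
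\end{thm}

The proof occupies \S\S\ref{sec:inv}--\ref{sec:symb} and uses no resolution of singularities. The characters are chosen first, with no control over where they ramify. The functions are then arranged so that at every point of the ramification locus one of them is close to $1$. Tame and wild ramification are thus treated alike.

In \S\ref{sec:Hasse} we show that the local invariants determine a class. This relies on theorems of Jannsen, Kerz, and Saito, and on a local-global principle over henselian fields which we prove there.

\subsection{Conventions and background}
We let $O=k$ if $k$ is finite, and otherwise $O$ is the ring of integers of $k$. A \emph{model} is a normal projective $O$-scheme $\kx$ with function field $K$, so that $\dim\kx=d$. Valuation rings are assumed to contain $O$, and $K_v$ denotes the henselisation at $v$.

If a field $\kappa$ is an $O$-algebra lying over $\mathfrak p\in\Spec(O)$, we set $\dim\kappa={\rm trdeg}(\kappa/\kappa(\mathfrak p))+\dim O/\mathfrak p$. For a valuation $v$ with value group $\Gamma_v$, Abhyankar's inequality reads
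\begin{equation}\label{eqn:Abh}
\dim_\QQ(\Gamma_v\otimes\QQ)+\dim\kappa(v)\leq d.
\end{equation}
If equality holds, then $\Gamma_v$ and $\kappa(v)/\kappa(\mathfrak p)$ are finitely generated.

In characteristic $p$, the coefficients $\ZZ/p^r(q)$ are the shifted logarithmic de Rham--Witt sheaves, as in \cite{Ka2}. We use the isomorphism $K^M_q(F)/n\simeq H^q(F,\ZZ/n(q))$ of \cite{BK,Vo}. It implies that $H^{q+1}(F,\ZZ/n(q))$ is the $n$-torsion subgroup of $H^{q+1}(F,\QQ/\ZZ(q))$.

\section{Local invariants}\label{sec:inv}

In this section we lift the local invariants of a class to rational numbers that still satisfy the reciprocity law.

\subsection{Flags}
A \emph{flag of length $r$} is a valuation $w$ of $K$ with lexicographically ordered value group $\ZZ^r$ and $\dim\kappa(w)=d-r$. The determinant of the values defines a homomorphism $\partial_w\colon K^M_r(K)\to\ZZ$, which up to sign is the iterated tame symbol. A \emph{flag} is a flag of length $d$. Its residue field is finite.

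Composing Kato's residue maps \cite[\S1]{Ka2} along a flag $v$ gives
$$\inv_v\colon H^{d+1}(K,\QQ/\ZZ(d))\to H^1(\kappa(v),\QQ/\ZZ)=\QQ/\ZZ.$$
It vanishes on classes that become zero over $K_v$. If a character $\chi$ is unramified at $v$ and takes the value $\chi(v)$ on the Frobenius, then, with a suitable choice of sign,
\begin{equation}\label{eqn:unr}
\inv_v(\chi\cup\xi)=\chi(v)\cdot\partial_v(\xi)\quad\text{for }\xi\in K^M_d(K).
\end{equation}
We write $\deg_v=[\kappa(v):\FF_p]\cdot\partial_v$. For a finite extension $K'/K$, the compatibility of norms and tame symbols gives $\deg_v\circ N_{K'/K}=\sum_{v'|v}\deg_{v'}$.

\begin{lem}\label{lem:sop}
Let $z_1,\ldots,z_r$ be a system of parameters at a point $y$ of a model. Then there is a flag $w$ of length $r$ with centre $y$ and $\partial_w\{z_1,\ldots,z_r\}\neq0$.
\end{lem}

\begin{proof}
Take the valuation of a component of $\{z_1=0\}$ through $y$. It is positive on $z_1$ and zero on the other $z_i$. These form a system of parameters at any point above $y$ of the normalisation of the component, and we continue by induction.
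\end{proof}

\subsection{Lifting the invariants}
Suppose a field $L$ contains $\FF_p$ or the henselisation $\QQ_p^h$ of $\QQ$ at $p$. Cup product with the unramified characters of this subfield defines a map
$$\theta_p\colon K^M_q(L)\otimes\QQ\to K^M_q(L)\otimes\QQ/\ZZ\to H^{q+1}(L,\QQ/\ZZ(q)).$$

\begin{lem}\label{lem:lift}
Let $\alpha\in H^{d+1}(K,\QQ/\ZZ(d))$, of odd order if $k$ has a real place. There exist $\xi_p\in K^M_d(K)\otimes\QQ$, indexed by the residue characteristics of $O$ and almost all zero, with the following properties.
\begin{enumerate}
\item[(i)] If $k$ is finite or $p$-adic, then $\alpha=\theta_p(\xi_p)$. If $k$ is a number field, the same holds over every extension of $K$ containing $\QQ^h_p$.
\item[(ii)] For a flag $v$ of residue characteristic $p$, the number $\lambda(v)=\deg_v(\xi_p)\in\QQ$ lifts $\inv_v(\alpha)$.
\item[(iii)] If $w$ is a flag of length $d-1$ and $\kappa(w)$ is a global field, then the sum of $\lambda(v)$ over all flags $v$ refining $w$ is zero.
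\end{enumerate}
\end{lem}

\begin{proof}
Let $m$ be the order of $\alpha$ and $c=d+1-e\in\{1,2\}$. For reasons of cohomological dimension, the Hochschild--Serre spectral sequence gives
$$H^{d+1}(K,\ZZ/m(d))=H^c(k,H^e(K\bar k,\ZZ/m(d))).$$
This includes the $p$-part in characteristic $p$, cf.\ \cite[\S1]{KS}. The coefficient module is generated by twisted symbols and $H^c(k,-)$ is right exact. So we may assume that
$$\alpha={\rm cor}_{K'/K}(\beta\cup a),$$
where $K'=Kk'$ for a finite extension $k'/k$, $a\in K^M_e(K')$, and $\beta\in H^c(k',\ZZ/m(c-1))$. If $k$ is finite, then $\beta$ is the restriction of a character of $\FF_p$, and (i) is the projection formula.

Otherwise, lift the invariants of $\beta$ at the primes $\mathfrak p$ of $k'$ to $b_{\mathfrak p}\in\QQ$, almost all zero. In the number field case we arrange $\sum b_{\mathfrak p}=0$. For $\mathfrak p|p$ choose $\pi_{\mathfrak p}\in k'$ of order one at $\mathfrak p$ and of order zero at the other primes above $p$, and put
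$$\xi_p=\sum_{\mathfrak p|p}\frac{b_{\mathfrak p}}{[\kappa(\mathfrak p):\FF_p]}\,N_{K'/K}\{\pi_{\mathfrak p},a\}.$$
Over the henselisation of $k'$ at any prime above $p$, the class $\beta$ is the image under $\theta_p$ of $\sum_{\mathfrak p|p}b_{\mathfrak p}[\kappa(\mathfrak p):\FF_p]^{-1}\{\pi_{\mathfrak p}\}$. Again (i) follows from the projection formula.

Assertion (ii) follows from (i) and (\ref{eqn:unr}). If $\kappa(w)$ has characteristic $p$, then (iii) says that a principal divisor has degree zero. If $\kappa(w)$ is a number field, the sum in (iii) equals
$$\pm\sum_{w'|w}\partial_{w'}(a)\,[\kappa(w'):k']\sum_{\mathfrak p}b_{\mathfrak p}=0.\qedhere$$
\end{proof}

We call $\alpha$ \emph{locally trivial} if all its invariants vanish.

\begin{cor}\label{cor:res}
A locally trivial class as in Lemma \ref{lem:lift} remains locally trivial over any finite extension of $K$. If $k$ is a number field, it also remains so over $Kk_{\mathfrak p}$ for every finite place $\mathfrak p$.
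\end{cor}

\begin{proof}
Let $v'$ be a flag of the larger field. If its restriction $v$ to $K$ is a flag, then $\deg_{v'}(\xi_p)$ is an integral multiple of $\deg_v(\xi_p)$. Otherwise, $\Gamma_v$ has rational rank less than $d$ and $\deg_{v'}(\xi_p)=0$.
\end{proof}

\section{A toric model}\label{sec:model}

The aim of this section is to find a model on which the invariants are concentrated at finitely many closed points and are given there by a single formula.

\subsection{Valuations of maximal rank}
The set of valuation rings of $K$ is compact in the constructible topology. By (\ref{eqn:Abh}), a valuation of rational rank $d$ has a finite residue field and value group isomorphic to $\ZZ^d$.

\begin{lem}\label{lem:val}
Let $v$ have rational rank $d$. Let $v(t_1),\ldots,v(t_d)$ be a basis of $\Gamma_v$ and let $u$ be a unit with $\kappa(v)=\FF_p(\bar u)$. Then every $w$ close to $v$ for which the $w(t_i)$ are linearly independent satisfies
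$$\Gamma_w=\bigoplus\ZZ\, w(t_i)\quad\text{and}\quad\kappa(w)=\FF_p(\bar u)\simeq\kappa(v).$$
Moreover, every neighbourhood of $v$ contains such a $w$ which is a flag.
\end{lem}

\begin{proof}
Choose $s_1,\ldots,s_d\in K^\ast$ with independent values, taking for $s_1$ a uniformiser of $v|_k$ if $k$ is infinite. Then $K$ is finite over $F=k(s_1,\ldots,s_d)$, and $v|_F$ is the monomial valuation associated with an ordering of $\ZZ^d$.

Let $v=v_1,\ldots,v_r$ be its extensions to $K$, with ramification indices $e_i$ and residue degrees $f_i$. By Kuhlmann's stability theorem \cite[Thm.\ 1.1]{Ku}, a valued function field without transcendence defect over a defectless field is defectless. Hence, $\sum e_if_i=[K:F]$.

For each $v_i$ choose a basis of the value group and a generator of the residue field, using the given ones for $v_1$. Choose disjoint neighbourhoods $\Omega_i$ of the $v_i$ on which the following open conditions hold:
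\begin{itemize}
\item the restriction to $k$ is $v|_k$;
\item each $s_a$ is a unit times the same monomial in the chosen basis as for $v_i$;
\item the chosen generator is a unit whose residue has the same minimal polynomial as for $v_i$.
\end{itemize}
If $w\in\Omega_i$ and $w|_F$ is monomial, then $w$ has ramification index at least $e_i$ and residue degree at least $f_i$.

Restriction of valuations from $K$ to $F$ is an open map, by quantifier elimination for algebraically closed valued fields. So a monomial valuation close to $v|_F$ has an extension in each $\Omega_i$. By the fundamental inequality it has no further extensions, and all the bounds are equalities. This proves the first assertion.

Finally, finitely many positive elements of an ordered group $\ZZ^d$ are also positive for the lexicographic order with respect to some basis. Together with openness, this gives the second assertion.
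\end{proof}

\begin{cor}\label{cor:T}
Every finite set $T_0\subset K^\ast$ is contained in a finite set $T\subset K^\ast$ with the following property. If $v(T_0)$ has rank $d$, then $v(T)$ generates $\Gamma_v$, and $\kappa(v)$ is generated over $\FF_p$ by the residue of a unit in $T$.
\end{cor}

\begin{proof}
These valuations form a closed, hence compact, set. Near each of them, the elements of $T_0$ are units times fixed monomials in the $t_i$, so Lemma \ref{lem:val} applies to all nearby members of the set. Now take a finite subcover.
\end{proof}

\subsection{Proper intersections}
Enlarge $T$ so that it generates $K$ over $k$, and let $M=\ZZ^T$. A smooth projective fan $\Delta$ in the dual of $M$ defines a toric $O$-scheme $X_\Delta$, whose open torus has a tautological $K$-point. The normalisation of the closure of this point is a model $\kx_\Delta$ which is finite over $X_\Delta$. For $\sigma\in\Delta$ we denote by $\kx_\sigma\subset\kx_\Delta$ the preimage of the corresponding orbit.

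The next lemma is an arithmetic version of a familiar property of tropical compactifications, cf.\ \cite{Te}.

\begin{lem}\label{lem:fan}
For suitable $\Delta$, one has $\dim\kappa(y)+\dim\sigma\leq d$ for all $\sigma\in\Delta$ and all $y\in\kx_\sigma$.
\end{lem}

\begin{proof}
Call $y$ bad if it violates the inequality. Under a refinement, the map between the orbits of $\sigma'\subset\sigma$ has fibres of dimension $\dim\sigma-\dim\sigma'$. Hence, bad points map to bad points.

Choose successive refinements $\Delta_1,\Delta_2,\ldots$ such that, for large $i$, any given $m\in M$ is non-negative or non-positive on each cone of $\Delta_i$. Suppose all the $\kx_{\Delta_i}$ have bad points. By K\"onig's lemma, there are cones $\sigma_i\in\Delta_i$ with nested relative interiors such that every $\kx_{\sigma_i}$ has a bad point.

For large $i$, the dimension $r$ of $\sigma_i$ is constant, and then $\kx_{\sigma_{i+1}}\to\kx_{\sigma_i}$ is quasi-finite. So the maximum of $\dim\kappa(y)$ on $\kx_{\sigma_i}$ becomes a constant $\delta>d-r$. It is attained at only finitely many points, and thus there is a compatible sequence $(y_i)$ of such points.

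Let $v$ dominate the union of the local rings at the $y_i$. Then $\dim\kappa(v)\geq\delta$. If $m\in M$ does not vanish on $\sigma_i$ for large $i$, then either $m$ or its inverse is regular and zero at $y_i$ for large $i$. So $v(m)\neq0$, and $v(M)$ has rank at least $r$. This contradicts (\ref{eqn:Abh}).
\end{proof}

\subsection{The invariants on the model}
Let $\alpha_1,\ldots,\alpha_s$ be as in Theorem \ref{thm2}. Applying Lemma \ref{lem:lift} to each of them gives a function $\lambda$ on the set of flags with values in $\frac1n\ZZ^s$. For divisors $D_i$ we write $D_J=\bigcap_{i\in J}D_i$.

\begin{prop}\label{prop:model}
There exist a model $\kx$, effective Cartier divisors $D_1,\ldots,D_d$ with $\dim D_J\leq d-|J|$ for all $J$, and elements $c_x\in\frac1n\ZZ^s$ for $x\in S=D_1\cap\cdots\cap D_d$ with the following properties.
\begin{enumerate}
\item[(i)] If a flag $v$ has centre $x\in S$ and $z_i$ is a local equation of $D_i$ at $x$, then
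$$\lambda(v)=c_x\,[\kappa(v):\kappa(x)]\,\partial_v\{z_1,\ldots,z_d\}.$$
For all other flags, $\lambda(v)=0$.
\item[(ii)] If $Z\subset\bigcap_{i\neq j}D_i$ is an integral curve whose function field is global, then $\sum_{x\in S}(D_j\cdot Z)_x\,c_x=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T_0$ contain the entries of all symbols occurring in the $\xi_p$. Choose $T$ as in Corollary \ref{cor:T} and $\Delta$ as in Lemma \ref{lem:fan}, and let $\kx$ be the model associated with the barycentric subdivision of $\Delta$.

Give a ray of the subdivision the colour $i$ if it is the barycentre of an $i$-dimensional cone of $\Delta$. The rays of any cone have distinct colours. Let $D_i$ be the pull-back of the sum of the toric divisors of colour $i$. By Lemma \ref{lem:fan}, whose conclusion persists under refinement, $D_i$ is empty for $i>d$ and $\dim D_J\leq d-|J|$.

At any point of $\kx$, every element of $T$ is a unit times a monomial in the local equations of the $D_i$ through that point. This proves (i) with $c_x\in\QQ^s$, where $c_x\neq0$ only if the exponent vectors of $T_0$ at $x$ have rank $d$.

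In that case, choose by Lemma \ref{lem:sop} a flag $v$ with centre $x$ and $\partial_v\{z_1,\ldots,z_d\}\neq0$. Corollary \ref{cor:T} applies to $v$, so the $v(z_i)$ form a basis of $\Gamma_v$. An element of $T$ of value zero is then a unit at $x$, and so $\kappa(v)=\kappa(x)$. Therefore, $c_x=\pm\lambda(v)\in\frac1n\ZZ^s$.

For (ii), the $z_i$ with $i\neq j$ form a system of parameters at the generic point of $Z$. Let $w$ be a flag of length $d-1$ as in Lemma \ref{lem:sop}. By (i), the sum in Lemma \ref{lem:lift}(iii) equals
$$\pm\,\partial_w\{z_i\}_{i\neq j}\cdot[\kappa(w):\kappa(Z)]\cdot\sum_x(D_j\cdot Z)_x\,c_x.$$
As it vanishes in $\QQ^s$, we may cancel the first two factors.
\end{proof}

\section{Constructing the symbols}\label{sec:symb}

In this section we prove Theorem \ref{thm2}. Throughout, $A=(\frac1n\ZZ/\ZZ)^s$.

\subsection{The characters}
We need a Grunwald--Wang theorem for closed points of a model. The argument adapts the method of Saltman \cite{Sa} and of Colliot-Th\'el\`ene and Sansuc \cite{CTS} to mixed characteristic.

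\begin{lem}\label{lem:GW}
Assume that $k$ is finite or that $n$ satisfies $(\ast)$. For a finite set of closed points of $\kx$, there exist an open neighbourhood $V$ and $\chi\in H^1(V,A)$ with arbitrarily prescribed Frobenius values $\chi(x)\in A$ at these points.
\end{lem}

\begin{proof}
We may assume $A=\ZZ/n$ with $n$ a prime power. Mapping a neighbourhood of the points to an affine space over $O$ that embeds them, we reduce to a semi-localisation $R$ of $O[t_1,\ldots,t_N]$ at closed points.

Over a field in which $n$ is invertible there is an exact sequence
$$1\to\ZZ/n\to F\to P\to1$$
with $F$ a flasque and $P$ a quasi-trivial torus, both split by adjoining $\mu_n$, see \cite[\S\S0--1]{CTS}.

First let $k$ be finite. If $p\nmid n$, then $P(R)\to\prod P(\kappa(x))$ is surjective, and so is $P(\kappa(x))\to H^1(\kappa(x),\ZZ/n)$ by Lang's theorem. If $n$ is a power of $p$, one lifts Witt vectors instead.

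Now let $k$ have characteristic zero. Let $\mathfrak a\subset O$ be the product of the primes below the given points, and let $\hat R$ be the $\mathfrak a$-adic completion of $R$. By the previous case there is a suitable torsor over $R/\mathfrak aR$, and it lifts to $\hat R$.

As $k(\mu_n)/k$ is cyclic, the theorem of Endo and Miyata shows that $F$ is a direct factor of a quasi-trivial torus. For each finite extension $k'/k$ with ring of integers $O'$, the ring $\hat R\otimes_OO'$ is regular and semi-local, so $\Pic(\hat R\otimes_Ok')=0$. Therefore, $H^1(\hat R\otimes k,F)=0$, and over $\hat R\otimes k$ our torsor comes from some $u\in P(\hat R\otimes k)$.

Since $P$ is open in an affine space and $R\to\hat R$ is faithfully flat, we can approximate $u$ by $u'\in P(R\otimes k)$. If the approximation is close enough, $u'/u$ is an $n$-th power. So the torsor over $R\otimes k$ defined by $u'$ becomes the given one over $\hat R\otimes k$. Normalisation commutes with the regular base change $R\to\hat R$. Hence, the torsor extends over $R$, and it has the required fibres.
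\end{proof}

\begin{lem}\label{lem:norm}
For $\chi\in H^1(V,A)$ there is an ideal sheaf $\ki\subset\ko_\kx$ with zero set $\kx\setminus V$ and the following property. If a valuation $v$ has centre $y\notin V$ and $f\in1+\ki_y$, then $\chi\cup\{f\}=0$ over $K_v$.
\end{lem}

\begin{proof}
Let $L/K$ be the \'etale algebra of the torsor and $\mathcal Y$ the normalisation of $\kx$ in $L$. The ideal $\mathfrak t={\rm Tr}(\ko_{\mathcal Y})$ is trivial on $V$. Put $\ki=\mathfrak t^2\mathcal J$, where $\mathcal J$ is the ideal of $\kx\setminus V$.

The ideal $\mathfrak t\ko_v$ is generated by $\tau={\rm Tr}(u)$ for some integral element $u\in L$, and $f=1+\tau^2\varepsilon$ with $v(\varepsilon)>0$. We have
$$N_{L/K}(1+\tau uY)=1+\tau^2(Y+Y^2g(Y))$$
with $g\in\ko_v[Y]$. By Hensel's lemma, $f$ is a norm from $L\otimes K_v$.
\end{proof}

\subsection{A moving lemma}
Fix $\chi$ and $\ki$ as above, and let $D_0\subset\kx$ be the closed subscheme defined by $\ki$. A closed point $y$ is \emph{split} if $y\in V$ and $\chi(y)=0$. A function $f\in K^\ast$ is \emph{good} at a point $y$ if $f\in\ko_{\kx,y}^\ast$ and $f-1\in\ki_y$. This is an open condition on $y$.

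\begin{lem}\label{lem:move}
Let $E$ be an effective Cartier divisor and $\Sigma\subset\kx\setminus E$ a finite set. Let $C\subset\kx$ be a reduced curve with no component in $E\cup D_0$ and with $C\cap E\cap D_0=\emptyset$. Assume that $\chi(E\cdot Z)=0$ for every component $Z$ of $C$ whose function field is global.

Then there exists $f\in K^\ast$ which is a local equation of $E$ at the points of $C\cap E$, is good at the points of $\Sigma$, and is good on $C\setminus E$ outside finitely many split points.
\end{lem}

\begin{proof}
\emph{The function on $C$.} Choose a finite set $Q\subset C$ of closed points that meets every component and contains $C\cap(E\cup D_0)$, the singular points of $C$, and the closed points in $\Sigma\cap C$. A component whose function field is local has only one closed point, which thus lies in $Q$.

Let $\mathfrak c$ be a high power of the radical of the normalisation of $\ko_{C,Q}$. Then $\mathfrak c\subset\ki\cdot{\rm rad}(\ko_{C,Q})$, and on each global component $\mathfrak c$ is divisible by the finite part of the conductor of $\chi$. Choose a generator $g_0$ of the ideal of $E$ in $\ko_{C,Q}$ which is congruent to $1$ modulo $\mathfrak c$ at the points of $Q\setminus E$ and positive at all real places.

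On a global component $Z$ we have ${\rm div}(g_0)=E\cdot Z+G$, with $G$ disjoint from $Q$. Artin reciprocity and the hypothesis give $\chi(G)=0$. By Chebotarev's theorem, the kernel of $\chi$ on the narrow ray class group modulo $\mathfrak c$ is generated by split points outside $Q$. So we can multiply $g_0$ by an element of $1+\mathfrak c$ to obtain a function $g$ whose zeros and poles outside $Q$ lie in a finite set $P\subset C\setminus Q$ of split points. Enlarge $P$ so that it meets each component that is a curve over a finite field.

\emph{An affine neighbourhood.} A line bundle on $C$ that has degree zero on all components over finite fields is torsion. Indeed, this holds on the normalisation by finiteness of class groups, and pull-back to the normalisation has finite kernel; compare the use of this fact in \cite{GLL}. Hence, some power of an ample line bundle of $\kx$ has a section over $C$ with zero set exactly $P$.

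By Serre vanishing, a power of this section extends to a section over $\kx$ that vanishes on $E\cap D_0$. By graded prime avoidance, the extension can be chosen non-zero at the points of $\Sigma$. Its non-vanishing locus $W$ is affine, contains $\Sigma$, misses $E\cap D_0$, and satisfies $W\cap C=C\setminus P$.

\emph{Extension to $W$.} The function $g$ on $C\cap W$, the function $0$ on $E\cap W$, and the function $1$ on $D_0\cap W$ agree on the scheme-theoretic intersections. As $E\cap W$ and $D_0\cap W$ are disjoint, they lift to some $f\in\ko(W)$. Using prime avoidance, we add an element of the ideal of $C\cup E\cup D_0$ so that $f$ is non-zero at the generic point of $\kx$ and at the points of $\Sigma$ outside this union.

At a point of $C\cap E$, the function $f$ is a multiple of a local equation of $E$, and the quotient restricts to a unit on $C$. So $f$ is itself a local equation. The remaining assertions hold by construction.
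\end{proof}

\subsection{End of proof of Theorem \ref{thm2}}
Take $\kx$, $D_i$, and $c_x$ as in Proposition \ref{prop:model}. By Lemma \ref{lem:GW}, there is $\chi=(\chi_1,\ldots,\chi_s)\in H^1(V,A)$ with $\chi(x)\equiv c_x$ for all $x\in S$. We may assume that $V$ meets every irreducible component of every $D_J$. Let $D_0$ be as above.

We construct $f_1,\ldots,f_d$ successively. Denote by $B_j$ the closed set of points at which none of $f_1,\ldots,f_j$ is good, with $B_0=\kx$. We require:
\begin{enumerate}
\item[(a$_j$)] for $i\leq j$, the function $f_i$ is a local equation of $D_i$ at the points of $S$;
\item[(b$_j$)] $\dim(B_j\cap D_J)\leq d-j-|J|$ for all $J\subset\{0,j+1,\ldots,d\}$;
\item[(c$_j$)] every point of $B_j\cap D_{j+1}\cap\cdots\cap D_d$ lies in $S$ or is split.
\end{enumerate}
These hold for $j=0$. Assume them for $j-1$, and put
$$Y=B_{j-1}\cap D_{j+1}\cap\cdots\cap D_d.$$
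Then $\dim Y\leq1$, the sets $Y\cap D_j$ and $Y\cap D_0$ are finite, and $Y\cap D_j\cap D_0$ is empty. Let $C$ be the union of the one-dimensional components of $Y$. Near $S$, the set $Y$ coincides with $\bigcap_{i\neq j}D_i$. In particular, $S\subset C$.

We claim that $\chi(D_j\cdot Z)=0$ for every global component $Z$ of $C$. If $Z$ meets $S$, then $Z\subset\bigcap_{i\neq j}D_i$, and this is Proposition \ref{prop:model}(ii). Otherwise, all points of $Z\cap D_j$ are split by (c$_{j-1}$).

Now apply Lemma \ref{lem:move} with $E=D_j$. For $\Sigma$ take the generic points outside $D_j$ of all the sets $B_{j-1}\cap D_J$ with $J\subset\{0,j+1,\ldots,d\}$. The resulting function $f_j$ satisfies (a$_j$). Components of these sets that lie in $D_j$ already satisfy the bound in (b$_j$), and $f_j$ is good at the generic points of all the others. This gives (b$_j$). Finally, a point of $Y$ at which $f_j$ is not good is split or lies in $Y\cap D_j$. So (c$_j$) follows from (c$_{j-1}$).

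It remains to compute the invariant of $\chi\cup\{f_1,\ldots,f_d\}$ at a flag $v$ with centre $y$. If $y\in S$, it is $\lambda(v)$ modulo $\ZZ^s$, by (\ref{eqn:unr}) and Proposition \ref{prop:model}(i). If $y\notin S$, then $\lambda(v)=0$, and by (c$_d$) one of the following holds.
\begin{itemize}
\item The point $y$ is split. Then $\chi(v)=0$.
\item Some $f_i$ is good at $y\in V$. Then $\partial_v\{f_1,\ldots,f_d\}=0$.
\item Some $f_i$ is good at $y\notin V$. Then $\chi\cup\{f_i\}$ vanishes over $K_v$ by Lemma \ref{lem:norm}.
\end{itemize}
In each case the invariant is zero.\qed

\section{The Hasse principle}\label{sec:Hasse}

For a prime $\ell$, let $N_\ell(K)$ be the group of locally trivial classes in $H^{d+1}(K,\QQ_\ell/\ZZ_\ell(d))$. The goal of this section is to show that it vanishes in the cases needed for Theorem \ref{thm1}.

\subsection{Finite fields}
Let $X$ be a smooth projective variety of dimension $d\geq1$ over a finite field of characteristic $p$. Kato's conjecture predicts that a class in the group $H^{d+1}(-,\QQ_\ell/\ZZ_\ell(d))$ of its function field is zero if its residues along all prime divisors of $X$ vanish. This was proved by Kerz and Saito \cite[Thm.\ 0.4]{KS} for $\ell\neq p$, and by Jannsen and Saito \cite{JS} for all $\ell$ when $d\leq4$.

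Theorem \ref{thm2} allows us to pass to fields that are not known to have a smooth projective model.

\begin{prop}\label{prop:fin}
If $k$ is finite, and $\ell\neq p$ or $d\leq4$, then $N_\ell(K)=0$.
\end{prop}

\begin{proof}
We use induction on $d$, starting with the trivial case of a finite field. By de Jong \cite{dJ}, some finite extension $K'/K$ has a smooth projective model. The residues of a locally trivial class are locally trivial, so induction and the results just quoted give $N_\ell(K')=0$. By Corollary \ref{cor:res}, the group $N_\ell(K)$ is killed by $[K':K]$.

On the other hand, it is divisible. Indeed, by Lemma \ref{lem:lift}(i), any $\alpha\in N_\ell(K)$ can be written as $\ell\alpha'$. The invariants of $\alpha'$ are killed by $\ell$, so Theorem \ref{thm2} provides a class $\beta$ with the same invariants and $\ell\beta=0$. Then $\alpha=\ell(\alpha'-\beta)$ with $\alpha'-\beta\in N_\ell(K)$.
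\end{proof}

\subsection{Weak approximation}
In this subsection and the next, all schemes lie over a field of characteristic zero containing $\mu_\ell$, and $K$ is not restricted to the fields of the introduction. Cohomology is \'etale, with coefficients in $\Lambda=\ZZ/\ell\simeq\mu_\ell$ unless indicated otherwise.

\begin{prop}\label{prop:WA}
Let $K/F$ be a finitely generated extension and $j>{\rm trdeg}(K/F)$. For finitely many distinct valuations $z$ of $F$ of rank one, the map
$$H^j(K)\to\prod_zH^j(K\otimes_FF_z)$$
is surjective.
\end{prop}

The proof needs two lemmas. In both, $S$ is a semi-local affine scheme, essentially of finite type over $F$.

\begin{lem}\label{lem:L}
Let $Z\subset S$ be closed, $\pi\colon B\to Z$ finite, and $\kg\in{\rm D}^+(S,\Lambda)$. For any morphism $\varphi\colon\pi_\ast\Lambda\to\kg|_Z$, the classes in $\varphi(H^1(B))$ lift to $H^1(S,\kg)$.
\end{lem}

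\begin{proof}
First consider a morphism $\psi\colon h_!\Lambda\to\kg|_Z$, where $h\colon T\to Z$ is affine and \'etale. It is an element of $H^0(T,\kg|_T)$. Lift $h$ to an affine \'etale map $\tilde h\colon\tilde T\to S$. By Gabber's affine base change theorem \cite{Ga}, the henselisation of $\tilde T$ along $T$ has the same cohomology as $T$. So, after replacing $\tilde T$ by an \'etale neighbourhood of $T$, the map $\psi$ extends to $\tilde h_!\Lambda\to\kg$.

Moreover, $H^1(S,\tilde h_!\Lambda)\to H^1(Z,h_!\Lambda)$ is surjective. To see this, embed $\tilde T$ as an open subscheme in a finite $S$-scheme $\bar T$, and let $I$ be the ideal of the complement. As $\bar T$ is semi-local, Kummer theory shows that classes on the right are represented by units on $\bar T_Z$ congruent to $1$ modulo $I$. These lift to units on $\bar T$ congruent to $1$ modulo $I$.

Call a class in $H^1(B)=H^1(Z,\pi_\ast\Lambda)$ elementary if it comes from $H^1(Z,h_!\Lambda)$ under some map $h_!\Lambda\to\pi_\ast\Lambda$. These classes form a subgroup, and it suffices to show that every $u\in H^1(B)$ is elementary.

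We show by noetherian induction on the closed subset $Z'\subset Z$ that $u$ agrees with an elementary class over $Z'$. Choose a non-empty affine open $U\subset Z'_{\rm red}$ over which $T=(B_U)_{\rm red}$ is \'etale. By induction, we may assume that $u$ vanishes over $Z'\setminus U$. Then $u|_{Z'}$ comes from $H^1(Z',h_!\Lambda)$ for $h\colon T\to Z'$. We conclude by applying the first two paragraphs to $Z'\subset Z$ and $\kg=\pi_\ast\Lambda$.
\end{proof}

For $g\colon W\to S$, the \emph{germ} along $Z$ of a class in $H^j(W)$ is its image in $H^j(Z,(Rg_\ast\Lambda)|_Z)$.

\begin{lem}\label{lem:cut}
Let $W$ be an $S$-scheme which is empty or the spectrum of a field. Let $f_1,\ldots,f_j$ be units on $W$ such that the closure of the image of $W$ in $(\PP^1_S)^j$ misses the vertices $\{0,\infty\}^j\times S$. If $Z_0,Z_1\subset S$ are disjoint closed subsets, then some class in $H^j(W)$ has the same germ as $\{f_1,\ldots,f_j\}$ along $Z_0$ and has germ zero along $Z_1$.
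\end{lem}

\begin{proof}
For $j=0$ the hypothesis says that $W$ is empty. For $j>0$, put $Z=Z_0\sqcup Z_1$ and $\kg=Rf_{1\ast}\Lambda$, where $f_1$ is viewed as a map $W\to\PP^1_S$.

Let $S'$ be the semi-localisation of $\PP^1_S$ at the points $0$ and $\infty$ of the closed fibres. The hypothesis can be checked over closed points, so it holds for $W\times_{\PP^1_S}S'$ and $f_2,\ldots,f_j$ over $S'$.

Let $\gamma_0\in H^{j-1}(\PP^1_Z,\kg)$ be the germ of $\{f_2,\ldots,f_j\}$ over $Z_0$ and zero over $Z_1$. By induction, there is $\gamma\in H^{j-1}(W)$ whose germ differs from $\gamma_0$ by a class $\varepsilon$ that vanishes on $S'_Z$. Then $\varepsilon$ vanishes on an open subset of $\PP^1_Z$ containing the sections $0$ and $\infty$. The complement $B\subset\GG_{m,Z}$ of this open subset is finite over $Z$, say via $\pi$.

Lift $\varepsilon$ to cohomology with supports in $B$, i.e.\ to a morphism $\Lambda_B\to\kg|_{\PP^1_Z}[j-1]$. By proper base change, its direct image is a morphism
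$$\varphi\colon\pi_\ast\Lambda\to(Rg_\ast\Lambda)|_Z[j-1].$$
Over $\GG_m$, multiplication by $\{f_1\}$ on $\kg$ is multiplication by the Kummer class of the coordinate $x$. Therefore, $\{f_1\}\cup\varepsilon=\pm\varphi(\{x\}|_B)$. By Lemma \ref{lem:L}, this is the germ of a class $\eta\in H^j(W)$. The class $\{f_1\}\cup\gamma-\eta$ has the required germs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:WA}]
Replacing $F$ by its algebraic closure in $K$, we may assume $K=F(X)$ with $X$ projective and geometrically integral.

Put $\square=\PP^1\setminus\{1\}$. The isomorphism ${\rm CH}^j(K,j)\simeq K^M_j(K)$ sends an admissible closed point of $\square^j_K$ to the norm of the symbol of its coordinates \cite{To}. By Bloch's moving lemma \cite{Bl}, in its cubical form \cite{Lev}, every class is represented by a cycle whose closure in $X\times\square^j$ meets all faces properly. As $j>\dim X$, this closure misses $X\times\{0,\infty\}^j$.

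Since $X$ is proper, we conclude that $H^j(K)$ is generated by corestrictions of symbols $\{f_1,\ldots,f_j\}$ over finite extensions $K'/K$ for which the closure of the image of $\Spec(K')$ in $(\PP^1_F)^j$ misses the vertices.

Apply Lemma \ref{lem:cut} with $W=\Spec(K'(\tau))$ and $S$ the semi-localisation of the $\tau$-line $\PP^1_F$ at $0$ and $\infty$, and take corestrictions. For any $\beta\in H^j(K)$ we obtain $\tilde\beta\in H^j(K(\tau))$ which becomes $\beta$ after base change to the henselisation of $F(\tau)$ at $0$, and becomes zero after base change to the henselisation at $\infty$.

These two identities hold on dense open subsets of $X\times T_0$ and $X\times T_\infty$, where $T_0$ and $T_\infty$ are \'etale over $\PP^1_F$ with rational points above $0$ and $\infty$. For all but finitely many $c\in F$, the class $\tilde\beta$ and both identities can be specialised at $\tau=c$.

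Choose $c$ very small at one of the valuations $z$ and very large at the others. By Hensel's lemma, $c$ lifts to $T_0(F_z)$ at the first and to $T_\infty(F_z)$ at the others. So $\tilde\beta(c)$ equals $\beta$ at the first valuation and zero at the others.

Finally, any class in $H^j(K\otimes F_z)$ is defined over $K\otimes F'$ for a finite subextension $F'\subset F_z$. Apply the above to $F'$, retaining the class at the induced valuation and killing it at all other extensions of the given valuations. Its corestriction to $K$ is the given class at $z$ and zero at the other given valuations.
\end{proof}

\subsection{Henselian base fields}
For curves over complete discretely valued fields, results of the following type are due to Kato \cite{Ka2} and to Harbater, Hartmann, and Krashen \cite{HHK1}. As in \cite{HHK1}, the proof uses a Mayer--Vietoris sequence.

\begin{prop}\label{prop:hens}
Let $E$ be henselian for a valuation of rank one, with valuation ring $\ko_E$. Let $K/E$ be finitely generated and $m>{\rm trdeg}(K/E)$. If $\alpha\in H^m(K)$ vanishes over $K_v$ for all valuations $v$ of rank one with $\ko_E\subset\ko_v$, then $\alpha=0$.
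\end{prop}

\begin{proof}
We use induction on the transcendence degree, the case of a finite extension being trivial. Choose a rational subfield $F=E(t)\subset K$. The points of the Berkovich projective line $\mathcal P$ over the completion of $E$ are the valuations $z$ of $F$ of rank one with $\ko_E\subset\ko_z$. By induction, applied over $F_z$, the class $\alpha$ vanishes on $K\otimes_FF_z$ for all $z\in\mathcal P$.

Let $\mathcal T$ be the inverse limit of the Berkovich curves of all finite subextensions of $\bar F/F$. It is a compact connected space on which ${\rm Gal}(\bar F/F)$ acts with quotient $\mathcal P$, and the stabilisers are the decomposition groups. Finite topological covers of projective Berkovich curves are algebraic by GAGA, so $H^1(\mathcal T,\Lambda)=0$. We refer to \cite{Be} for these facts.

For a closed set $A\subset\mathcal P$, let $\Lambda[A]$ be the discrete Galois module of locally constant $\Lambda$-valued functions on its preimage in $\mathcal T$. By Shapiro's lemma, $H^\ast(K,\Lambda[z])=H^\ast(K\otimes_FF_z)$. Also, $\Lambda[z]$ is the colimit of the $\Lambda[A]$ over the closed neighbourhoods $A$ of $z$.

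The space $\mathcal P$ is compact and has a basis of open sets with finite boundary. Hence, it has a finite closed cover $(A_i)$ with finite pairwise intersections such that $\alpha$ vanishes in every $H^m(K,\Lambda[A_i])$. Put $I_z=\{i\mid z\in A_i\}$. As $\mathcal T$ is connected and $H^1(\mathcal T,\Lambda)=0$, the sequence
$$0\to\Lambda\to\bigoplus_i\Lambda[A_i]\to\bigoplus_z\Lambda[z]^{I_z}/\Lambda[z]\to0$$
is exact, and only finitely many $z$ contribute.

So $\alpha$ is the boundary of a class of degree $m-1$ with values in the last module. Since $m-1>{\rm trdeg}(K/F)$, Proposition \ref{prop:WA} shows that this class comes from $\bigoplus_iH^{m-1}(K,\Lambda)$, and hence from the middle module. Therefore, $\alpha=0$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm1}}
We return to the notation of the introduction.

\begin{prop}\label{prop:zero}
The group $N_\ell(K)$ vanishes in the following cases.
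\begin{enumerate}
\item[(i)] $k$ is $p$-adic, and $\ell\neq p$ or $e\leq4$.
\item[(ii)] $k$ is a number field, $e\leq4$, and $\ell$ is odd or $k$ has no real place.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We use induction on $e$, the case $e=0$ being local class field theory. Let $\alpha\in N_\ell(K)$ be killed by $\ell$. By Corollary \ref{cor:res}, we may assume $\mu_\ell\subset k$. By Proposition \ref{prop:hens}, it then suffices to show that $\alpha$ vanishes over $K_v$ for every $v$ of rank one. Write $\alpha=\theta_p(\xi)$ as in Lemma \ref{lem:lift}, and put $\kappa=\kappa(v)$.

Lifting unramified characters and units defines homomorphisms
$$\iota\colon H^{q+1}(\kappa,\QQ/\ZZ(q))\to H^{q+1}(K_v,\QQ/\ZZ(q)).$$
Away from the characteristic of $\kappa$ this is standard. For the $p$-part it is Kato's map \cite{Ka1}. Its construction uses only that a unit is a norm from an unramified extension if its residue is a norm, so it does not need $v$ to be discrete.

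Let $r$ be the rational rank of $v$. Choose $t_1,\ldots,t_r\in K^\ast$ with independent values such that all entries of $\xi$ are units times monomials in the $t_i$. If $\Gamma_v$ is finitely generated, take the $v(t_i)$ to be a basis. Then
$$\xi=\sum_I\{t_i\}_{i\in I}\cdot\xi_I,$$
where $\xi_I$ is a combination of symbols of units of degree $d-|I|$. Over $K_v$, the class $\alpha$ is thus the sum of the classes $\pm\{t_i\}_{i\in I}\cup\iota(\theta_p(\bar\xi_I))$.

The group $H^{q+1}(\kappa,\QQ/\ZZ(q))$ is zero for $q>\dim\kappa$. So by (\ref{eqn:Abh}) all terms vanish, except possibly the one with $I=\{1,\ldots,r\}$ when $r+\dim\kappa=d$. In this case, $\kappa$ is finitely generated, either over $k$ of transcendence degree less than $e$, or over $\FF_p$ of transcendence degree at most $e$.

If $u$ is a flag of $\kappa$, the composite of $v$ and $u$ has rational rank $d$. By Lemma \ref{lem:val}, there is a nearby flag $w$ of $K$ with $\deg_w(\xi)=\pm\deg_u(\bar\xi_I)$. Hence, $\theta_p(\bar\xi_I)$ is locally trivial. Its $\ell$-primary part vanishes by induction or by Proposition \ref{prop:fin}, and so $\alpha$ vanishes over $K_v$.

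(ii) By Jannsen's theorem \cite{Ja}, the map
$$H^{d+1}(K,\QQ_\ell/\ZZ_\ell(d))\to\bigoplus_{\mathfrak p}H^{d+1}(Kk_{\mathfrak p},\QQ_\ell/\ZZ_\ell(d))$$
is injective, where $\mathfrak p$ runs through the places of $k$. The archimedean terms vanish by our assumption. At the finite places we apply Corollary \ref{cor:res} and (i).
\end{proof}

Cases (i) and (ii) of Theorem \ref{thm1} now follow from Theorem \ref{thm2} and Proposition \ref{prop:zero}. Note that $(\ast)$ is automatic in case (ii).

In case (iii), write $n=n'p^r$ with $p\nmid n'$. Theorem \ref{thm2} and Proposition \ref{prop:fin} provide $f_1,\ldots,f_d$ that work for the prime-to-$p$ parts of the $\alpha_j$. Multiplying the $f_i$ successively by suitable $n'$-th powers, we may assume that the forms $df_i/f_i$ are a basis of $\Omega^1_K$.

The group $H^{d+1}(K,\ZZ/p(d))$ is a quotient of $\Omega^d_K$. Under this presentation, the form $a\,df_1/f_1\wedge\cdots\wedge df_d/f_d$ maps to $\chi_a\cup\{f_1,\ldots,f_d\}$, where $\chi_a$ is the Artin--Schreier character of $a\in K$. So every class modulo $p$ is a symbol with entries $f_1,\ldots,f_d$.

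Since $H^1(K,\ZZ/p^r)\to H^1(K,\ZZ/p)$ is surjective, induction on $r$ gives the same for every class modulo $p^r$. Adding the characters for the two parts of each $\alpha_j$ completes the proof.\qed

\end{document}
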